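\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{Def}{Definition}[section]
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\vp}{\varphi}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pf}{{\it Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large \textbf{Classification of semisimple algebraic Frobenius manifolds
of arbitrary degrees and nonlocal Hamiltonian operators with algebraic
coefficients}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
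\end{center}

\bigskip

\section{Introduction}

This paper gives the complete list of semisimple algebraic Frobenius
manifolds, in all dimensions and with no restriction on the degrees. It
thereby determines which of the nonlocal Hamiltonian operators attached by
Mokhov \cite{Mo} to semisimple Frobenius manifolds have algebraic
coefficients. The list comes from a description of all algebraic solutions of
the underlying $N\times N$ isomonodromy equations. Apart from constant
$2\times2$ summands, such a solution is uniquely encoded by two objects
(Theorem \ref{main}). The first is a sequence of $N$ roots of a finite Coxeter
group $W$ whose reflections generate $W$ and have a product $w$ with
$N=\operatorname{rank}W+\dim\ker(w-1)$. The second is a self-dual family of
filtrations on the eigenspaces of $w$. Every such pair occurs, and the solution
is found from it by linear algebra on a $W$-covering of the sphere. This
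answers Dubrovin's question \cite[Appendix F]{D1} of which finite orbits of the
braid group carry algebraic solutions. We also find exactly when the potential
is an algebraic function of the flat coordinates (Theorem \ref{pot}).

Three consequences are derived in the last section. Dubrovin's conjecture that
semisimple polynomial Frobenius manifolds come from orbit spaces of Coxeter
groups holds with no assumption on the degrees. The semisimple quantum
cohomology of a projective manifold is algebraic only for a point and the
projective line. Finally, in every dimension $N\ge2$ there are irreducible
semisimple algebraic potentials with positive degrees whose Stokes matrices are
not those of a quasi-Coxeter class.

Let us recall the objects involved. A function $\Phi(t^1,\ldots,t^N)$ satisfies
the {\it equations of associativity} for a constant nondegenerate symmetric
matrix $\eta_{ab}$ if
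\begin{equation}
\Phi_{abp}\eta^{pq}\Phi_{qrs}=\Phi_{arp}\eta^{pq}\Phi_{qbs}. \label{wdvv}
\end{equation}
Here subscripts of $\Phi$ denote derivatives, and repeated upper and lower
indices are summed. It was shown in \cite{Mo} that each solution gives a
Hamiltonian operator of hydrodynamic type with flat metric,
\begin{equation}
L^{ab}=\eta^{ab}\frac{d}{dx}+\eta^{pq}(C_p)^a_r\,t^r_x
\Big(\frac{d}{dx}\Big)^{-1}\!\circ(C_q)^b_s\,t^s_x,\qquad
(C_p)^a_b=\eta^{aq}\Phi_{qpb}, \label{op}
\end{equation}
together with a bi-Hamiltonian hierarchy and a flat submanifold with flat
normal bundle whose Weingarten operators are the $C_p$.

The solution defines a {\it Frobenius manifold} of {\it charge} $d$ and
{\it degrees} $d_a$ if $\Phi_{1ab}=\eta_{ab}$ and $E\Phi-(3-d)\Phi$ is at most
quadratic, where $E=\sum_a(d_at^a+\nu^a)\pa/\pa t^a$, $d_1=1$, and $\nu^a=0$
whenever $d_a\ne0$. Only {\it semisimple} Frobenius manifolds are considered
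here. Near a generic point of such a manifold the eigenvalues $u_1,\ldots,u_N$
of $\cU=E^aC_a$ are local coordinates, called {\it canonical}. We call the
manifold {\it algebraic} if its metric has algebraic coefficients in the
canonical coordinates. This is so whenever the metric, the multiplication and
$E$ are algebraic in some coordinate system, in particular when $\Phi$ is an
algebraic function.

For $N=3$ the classification problem reduces to a family of Painlev\'e VI
equations, and it was solved by Dubrovin and Mazzocco \cite{DM} and, in the
resonant case, by Mazzocco \cite{Ma}. For general $N$, Hertling \cite{He}
classified the polynomial potentials with positive degrees. A further
conjecture of Dubrovin (see \cite{Di}) relates algebraic potentials with
positive degrees to {\it quasi-Coxeter} elements, that is, products of
$\operatorname{rank}W$ reflections generating $W$. Examples supporting it were
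built by Pavlyk \cite{Pa}, Dinar \cite{Di} and Sekiguchi \cite{Se}. The finite
braid orbits of Stokes matrices were described by Stefanov \cite{St}; see also
Michel \cite{Mi}. A finite orbit is necessary for algebraicity, but it is not
sufficient. Our construction uses two known ideas: Frobenius structures on
spaces of coverings \cite[Lecture 5]{D1}, \cite{KK}, and the choice of an
opposite filtration or Lagrangian subspace \cite{Sa}, \cite{LM}, \cite{Gi}.

We shall use the following form of the equations of associativity
\cite[Lecture 3]{D1}. Put $\pa_i=\pa/\pa u_i$,
$U=\operatorname{diag}(u_1,\ldots,u_N)$ and $E_i=\pa_iU$.

\begin{lem}[Dubrovin] \label{dub}
Semisimple Frobenius manifolds are given locally by pairs $(V,\psi_1)$ of the
following kind. The matrix $V(u)$ is a diagonalizable solution of
\begin{equation}
\pa_iV=[V_i,V],\qquad V=[\Gamma,U],\quad V_i=[\Gamma,E_i], \label{iso}
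\end{equation}
where $\Gamma=(\gamma_{ij})$ is symmetric with zero diagonal. The vector
$\psi_1$ solves
\begin{equation}
\pa_i\psi=V_i\psi, \label{L0}
\end{equation}
has no zero components, and satisfies $V\psi_1=-\frac d2\psi_1$. Complete it to
a fundamental matrix $\Psi=(\psi_{ia})$ of (\ref{L0}) with columns $\psi_a$
such that $V\psi_a=\mu_a\psi_a$. Then
\begin{equation}
\eta_{ab}=\psi_a^T\psi_b,\qquad d_a=1+\mu_1-\mu_a,\qquad
d\Phi_{ab}=\sum_i\psi_{ia}\psi_{ib}\,du_i, \label{rec}
\end{equation}
and $t_a=\eta_{ab}t^b$ equals $\Phi_{1a}$ up to a constant. In canonical
coordinates the metric is $\sum_i\psi_{i1}^2du_i^2$, and
$C_a=\operatorname{diag}(\psi_{ia}/\psi_{i1})$.
\end{lem}

In Sections 2--5 we study all solutions of (\ref{iso}), diagonalizable or not.
A solution is {\it algebraic} if its entries are algebraic functions of $u$. It
is {\it irreducible} if no renumbering makes it block diagonal.

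\section{Linear problems and the braid group}

Write $\pa=\pa/\pa\la$. The equations (\ref{iso}) ensure the compatibility of
each of the systems
\begin{align}
\pa_zY&=(U+V/z)Y, & \pa_iY&=(zE_i+V_i)Y, \label{L1}\\
(U-\la)\pa\vp&=(V+\tfrac12)\vp, & \pa_i\vp&=V_i\vp-E_i\pa\vp. \label{L2}
\end{align}
The facts listed before Lemma \ref{lap} are classical; see \cite{BJL} and
\cite[Lectures 4, 5]{D2}. We work near a generic point $u^0$ of the domain
$$
D=\{\operatorname{Im}u_1<\cdots<\operatorname{Im}u_N\}.
$$
Let $l_i$ be the horizontal ray going to the left from $u_i$, with
$\arg(\la-u_i)=\pi$ on it. Let $\Pi$ be a half-plane
$\operatorname{Re}\la\ll0$ with a fixed branch of $\log\la$.

The solutions of (\ref{L2}) in $\Pi$ carry the constant symmetric form
$(\vp,\chi)=\vp^T(\la-U)\chi$. There is a unique solution $\al_i$ whose
continuation along $l_i$ has the form
\begin{equation}
\al_i=\sqrt2\,(\la-u_i)^{-1/2}\big({\bf e}_i+O(\la-u_i)\big), \label{root}
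\end{equation}
where ${\bf e}_i$ is the $i$th coordinate vector and the last factor is
holomorphic at $u_i$. One has $(\al_i,\al_i)=2$. The solutions orthogonal to
$\al_i$ are holomorphic at the end of $l_i$, and the loop around $u_i$ along
$l_i$ acts as the reflection $r_i\vp=\vp-(\vp,\al_i)\al_i$.

The Laplace integrals
\begin{equation}
Y_i=\kappa z^{1/2}\int_{l_i}e^{z\la}\al_i\,d\la,\qquad
\operatorname{Re}z>0, \label{Yi}
\end{equation}
form a basis of the space $\cY$ of solutions of (\ref{L1}). For a suitable
constant $\kappa$, their continuations satisfy
\begin{equation}
(Y_1,\ldots,Y_N)=(1+O(1/z))e^{zU},\qquad z\to\infty,\quad
|\arg z|\le\pi/2. \label{as}
\end{equation}
The bilinear form $[Y,Y']=Y(e^{\pi\ii}z)^TY'(z)$ is constant. Its matrix $S$ in
this basis is the {\it Stokes matrix}. It is upper unitriangular, and $G=S+S^T$
is the Gram matrix of the $\al_i$. So if $(Y,Y')=[Y,Y']+[Y',Y]$, the linear map
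$p:Y_i\mapsto\al_i$ preserves the symmetric forms. The reflection of $\cY$ in
$Y_i$ is again denoted by $r_i$. The product $c=r_1\cdots r_N=-S^{-1}S^T$
satisfies
\begin{equation}
[Y,cY']=-[Y',Y],\qquad Y(e^{2\pi\ii}z)=-(cY)(z). \label{cox}
\end{equation}
Thus $c$ preserves $[\ ,\ ]$, and its eigenvalues are $-e^{2\pi\ii\mu}$, where
$\mu$ runs over the eigenvalues of $V$. The radical of the symmetric form on
$\cY$ is $\cR=\ker(c-1)$.

The braid group $B_N$ acts on bases of vectors of square $2$ by
$$
\sigma_i:(Y_i,Y_{i+1})\mapsto(r_iY_{i+1},Y_i).
$$
Bases obtained from (\ref{Yi}) by braids and changes of signs are called
{\it distinguished}. The action commutes with isometries, and it preserves both
the product $c$ and the unitriangularity of $[\ ,\ ]$. On Gram matrices it is
given by polynomials with integer coefficients. The braid $\sigma_i^2$ applies
$-r_ir_{i+1}$ to $Y_i$ and $Y_{i+1}$, and the central full twist $\Delta$
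applies $-c$ to the whole basis. Suppose that $V$ and the $Y_i$ are continued
along a loop in $\{u_i\ne u_j\}$. Then the basis (\ref{Yi}) of the new branch
is obtained from the continued basis by the pure braid of the loop, up to
signs.

\begin{lem} \label{lap}
Let $Y\in\cR$. Then $p(Y)=0$ if and only if $z^{-1/2}Y(z,u^0)$ is entire. In
this case $z^{-1/2}Y(z,u)$ is entire for all $u$ near $u^0$.
\end{lem}

\pf The solution $p(Y)$ is orthogonal to all $\al_i$, so it is entire in $\la$.
It has power growth, so it is a polynomial. Deforming the rays in (\ref{Yi})
inside $\Pi$, we see that $z^{-1/2}Y$ differs by an entire function from
$\kappa\int_{\la_0}^{-\infty}e^{z\la}p(Y)\,d\la$, where $\la_0\in\Pi$. This
integral has a pole at $z=0$ unless $p(Y)=0$. \epf

\section{Monodromy of algebraic solutions}

By the {\it components} of $G$ we mean those of the graph whose edges are the
pairs $i\ne j$ with $G_{ij}\ne0$. The next lemma is essentially Stefanov's
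theorem \cite{St}. We give a short independent proof; the use of principal
minors in its last step follows \cite{Mi}.

\begin{lem} \label{fin}
Let $G$ have a finite braid orbit, and let $G_{ij}\in2\cos\pi\Q$ for each
component $\{i,j\}$ with two vertices. Then the eigenvalues of $c$ are roots of
unity, $G$ is real and positive semidefinite, and the $r_i$ generate a finite
group on $\cY/\cR$.
\end{lem}

\pf Braids preserve the sizes of the components. Any subsequence of a basis can
be moved, unchanged, to its right end by a braid. Hence the principal
submatrices of $G$ also have finite orbits.

First we show that every entry $a$ of a matrix in the orbit lies in
$2\cos\pi\Q$. We may assume that $a=(Y_i,Y_{i+1})$ belongs to a component with
at least three vertices. Then some other basis vector defines a nonzero linear
form on the plane spanned by $Y_i,Y_{i+1}$. A power of $\sigma_i^2$ fixes the
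Gram matrix, so a power of $r_ir_{i+1}$ fixes this form. Thus $r_ir_{i+1}$ has
a root of unity as an eigenvalue on the plane. Its determinant there is $1$ and
its trace is $a^2-2$, which proves the claim.

Let $B'\subset B_N$ be the stabilizer of $G$. For $\beta\in B'$ let $g_\beta$
be the isometry taking the basis to its image under $\beta$. It commutes with
$c$. Fix an eigenvalue $\zeta$ of $c$. The determinant of $g_\beta$ on the
corresponding generalized eigenspace defines a homomorphism $\chi$ from $B'$ to
the torsion-free group $\C^*/\{\text{roots of unity}\}$. If $\beta\in B'$ is
conjugate in $B_N$ to a power of $\sigma_i$, then the eigenvalues of $g_\beta$
are roots of unity by the previous paragraph, and $\chi(\beta)=1$. The value at
$\sigma_i$ of the transfer of $\chi$ to $B_N$ is a product of values of $\chi$
at such elements. So the transfer is trivial. Its value at the central element
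$\Delta\in B'$ is $\chi(\Delta)^{[B_N:B']}$, and $g_\Delta=-c$. Hence $\zeta$
is a root of unity.

It follows that $\det G=\det(1-c)\ge0$, since $c$ is real. The same argument
applies to all principal submatrices, so $G$ is positive semidefinite. It also
applies to the Galois conjugates of $G$. For a product $g$ of the $r_i$, the
numbers $(gY_i,Y_j)$ are therefore integers of a fixed number field with all
conjugates in $[-2,2]$. There are finitely many such integers, and these
numbers determine $g$ on $\cY/\cR$. \epf

Under the assumptions of Lemma \ref{fin}, call $\delta$ a {\it collision
vector} if $\delta=Y_i-Y_{i+1}$ for some distinguished basis with
$(Y_i,Y_{i+1})=2$. Since $G$ is semidefinite, collision vectors lie in $\cR$.

\begin{lem} \label{col}
Collision vectors span $\cR$.
\end{lem}

\pf We use two results on finite real reflection groups. A factorization of an
element into reflections is a shortest one if and only if its roots are
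linearly independent \cite[Lemma 3]{Ca}. A factorization that is not a shortest
one can be transformed by a braid so that its first two factors coincide
\cite[Corollary 1.4]{LR}. So if $\cR\ne0$, there is a distinguished basis in
which $Y_1-Y_2$ is a collision vector. Then $\cR$ is the sum of $\C(Y_1-Y_2)$
and the radical of the span of $Y_2,\ldots,Y_N$. The lemma follows by induction
on $N$. \epf

\begin{lem} \label{mon}
Let $V$ be algebraic. Then $G$ has a finite braid orbit. For any distinguished
basis and any $i$ there is an even $l>0$ with the following property. The
operator $g$ taking the basis to its image under $\sigma_i^{2l}$ is induced by
continuation in $u$ along a loop preserving the branch of $V$. Consequently,
$$
(gY)(z,u^0)=T(z)Y(z,u^0),\qquad Y\in\cY,
$$
where the matrix $T(z)$ is an entire function.
\end{lem}

\pf Every pure braid is represented by a loop avoiding the singularities of all
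branches of $V$. There are finitely many branches at $u^0$, and each determines
its matrix $G$. So the orbit is finite.

Choose $l$ so that $\sigma_i^{2l}$ fixes the Gram matrix of the given basis and
a corresponding loop fixes the branch of $V$. Continuation along this loop, in
one of its two directions, induces $g\varepsilon$. Here $\varepsilon$ is an
isometry changing the signs of some basis vectors. The signs are constant on
components, so $\varepsilon$ commutes with $g$ and disappears when $l$ is
doubled. Finally, $T(z)$ is the transport matrix along the loop for the
equations $\pa_iY=(zE_i+V_i)Y$, whose coefficients are entire in $z$. \epf

\begin{lem} \label{split}
Every algebraic solution of (\ref{iso}) is a direct sum of constant $2\times2$
blocks and an algebraic solution with rational eigenvalues.
\end{lem}

\pf If Lemma \ref{fin} applies, the eigenvalues of $V$ are rational. Otherwise
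there is a component $\{i,j\}$ with $G_{ij}\notin2\cos\pi\Q$. Make $Y_i,Y_j$
adjacent and take $g$ from Lemma \ref{mon}. It fixes the other basis vectors
and has no eigenvalue $1$ on the span of $Y_i,Y_j$. So the projector onto this
span is a polynomial in $g$, and it acts on solutions by an entire matrix
$P(z)$. By (\ref{as}), $P(z)\to E_i+E_j$ as $z\to\infty$ in the closed right
half-plane. The projector is self-adjoint for $[\ ,\ ]$, so $P(-z)^T=P(z)$. By
Liouville's theorem $P=E_i+E_j$. Then (\ref{L1}) shows that $E_i+E_j$ commutes
with $V$. Thus a $2\times2$ block splits off, and it is constant by
(\ref{iso}). We conclude by induction on $N$. \epf

The next statement gives the condition that algebraicity imposes beyond the
finiteness of the orbit. Let $\cY_1$ be the generalized eigenspace of $c$ for
the eigenvalue $1$.

\begin{prop} \label{nec}
Let $V$ be algebraic with rational eigenvalues. Then $\ker p=\cR$, so the span
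$M$ of the $\al_i$ is the reflection representation of a finite Coxeter group.
Let $m=\dim M$, let $w$ be the action of $r_1\cdots r_N$ on $M$, and let
$k=\dim\ker(w-1)$. Then
$$
N=m+k,\qquad \dim\cR=k,\qquad \dim\cY_1=2k,
$$
and $\cR$ is its own orthogonal complement in $\cY_1$ with respect to
$[\ ,\ ]$.
\end{prop}

\pf The eigenvalues of $c$ are roots of unity, so Lemma \ref{fin} applies. Let
$\delta=Y_i-Y_{i+1}$ be a collision vector. Unitriangularity and $\delta\in\cR$
give $[\delta,Y_i]=[\delta,Y_{i+1}]=1$ and $[\delta,Y_j]=0$ for the other $j$.
Also, $r_ir_{i+1}$ adds $2\delta$ to $Y_i$ and to $Y_{i+1}$. So the operator of
Lemma \ref{mon} is
\begin{equation}
gY=Y+2l[\delta,Y]\,\delta,\qquad
T(z)=1+2l\,\delta(z)\,\delta(e^{\pi\ii}z)^T. \label{tv}
\end{equation}
By (\ref{cox}) the function $z^{-1/2}\delta$ is single-valued. It is
meromorphic at the regular singular point $z=0$. A pole of order $n\ge1$ would
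give $T$ a pole of order $2n-1$. Hence $z^{-1/2}\delta$ is entire. Lemmas
\ref{lap} and \ref{col} now give $p(\cR)=0$. The inclusion $\ker p\subset\cR$
is clear.

Since $w$ has finite order, $\dim\cY_1=\dim\cR+k$, and $c-1$ embeds
$\cY_1/\cR$ in $\cR$. So $k\le\dim\cR$. The form $[\ ,\ ]$ is nondegenerate on
$\cY_1$, because it is $c$-invariant. It vanishes on $\cR$, because the
solutions in $\cR$ tend to zero as $z\to0$. So $2\dim\cR\le\dim\cR+k$.
Therefore $N-m=\dim\cR=k$, and the remaining assertions follow. \epf

\section{Coverings and Lagrangian subspaces}

We now construct solutions from Coxeter groups. Let $W$ be a finite Coxeter
group of rank $m$, possibly reducible. Let $M\cong\C^m$ be its complexified
reflection representation, with the invariant bilinear form $(\ ,\ )$. All
roots are normalized to have square $2$.

\begin{Def}
A sequence of roots $\al=(\al_1,\ldots,\al_N)$ is called minimal if its
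reflections $r_i$ generate $W$ and $N=m+k$, where $k=\dim\ker(w-1)$ and
$w=r_1\cdots r_N$.
\end{Def}

By \cite{DLM}, the elements $w$ that arise in this way are the quasi-Coxeter
elements of parabolic subgroups of $W$. For a symmetric group, minimal
sequences describe coverings of genus zero.

Fix a minimal sequence and $u\in D$. Consider functions $f:\Pi\to M$ that
continue along all paths in $\C\setminus\{u_1,\ldots,u_N\}$ with at most power
growth, and are carried into $r_if$ by the loop around $u_i$ along $l_i$. They
are equivariant meromorphic functions on a $W$-covering of the sphere. Near the
end of $l_i$, the function $(f,\al_i)$ expands in half-odd powers of $\la-u_i$,
and the part of $f$ orthogonal to $\al_i$ expands in integer powers. Let $P_u$
be the space of such functions for which
\begin{equation}
f=b_i(f)\,\frac{\al_i}{\sqrt2}\,(\la-u_i)^{-1/2}+O(1),\qquad 1\le i\le N,
\label{bi}
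\end{equation}
with constants $b_i(f)$. Let $O_u\subset P_u$ be the subspace where all $b_i$
vanish. Since arbitrary poles over $\infty$ are allowed, the $b_i(f)$ can be
prescribed freely. Clearly $\pa O_u\subset P_u$. If $f\in O_u$ depends
holomorphically on $u$, then
\begin{equation}
\pa_if\in P_u,\qquad b_j(\pa_if)=-\delta_{ij}\,b_i(\pa f). \label{var}
\end{equation}

The monodromy along a large positive circle is one of $w^{\pm1}$. For $s\in\Q$
let $M_s$ be its eigenspace with eigenvalue $e^{2\pi\ii s}$. The spaces $M_s$
and $M_{-s}$ are dual to each other. Expansion at infinity embeds our functions
in the space of formal series
$$
K=\Big\{\sum_{s\le s_0}f_s\la^s:\ f_s\in M_s,\ s_0\in\Q\Big\}.
$$
The subspaces $K_{\le A}$ and $K_{<A}$ are defined by bounds on the exponents.
Let $\langle f,g\rangle$ be the coefficient of $\la^{-1}$ in $(f,g)$. Then
\begin{equation}
\langle\pa f,g\rangle=-\langle f,\pa g\rangle,\qquad
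\langle\la\pa f,g\rangle+\langle f,\la\pa g\rangle=-\langle f,g\rangle.
\label{parts}
\end{equation}
The form $\Omega(f,g)=\langle f,\pa g\rangle=\sum_ss\,(f_{-s},g_s)$ is
skew-symmetric, and its kernel is the space of constants $M_0$. For
$f,g\in P_u$ the function $(f,g)$ is rational, and the residue theorem gives
\begin{equation}
\langle f,g\rangle=\sum_ib_i(f)\,b_i(g). \label{res}
\end{equation}

\begin{lem} \label{rr}
$K=O_u\oplus K_{\le0}$ for every $u\in D$.
\end{lem}

\pf Equivariant holomorphic functions on the covering form a vector bundle of
rank $m$ on the sphere. Its spaces $H^0$ and $H^1$ are the kernel and the
cokernel of $O_u\to K/K_{\le0}$. A global section is a constant $W$-invariant
vector, so $H^0=0$. The degree of the bundle is minus the sum of the local
exponents, taken in $[0,1)$. These add up to $1/2$ at each $u_i$. They add up
to $(m-k)/2$ at infinity, since $w$ is real. So the degree is $-(N+m-k)/2=-m$,
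and $H^1=0$ by the Riemann--Roch theorem. \epf

The coverings form an algebraic family. Indeed, the fundamental group of
$\{(\la,u):\la\ne u_i,\ u_i\ne u_j\}$ is a semidirect product of a free group
and the pure braid group. Our homomorphism from the free group to $W$ is fixed
by a subgroup of finite index of the pure braid group. It therefore defines a
finite unramified covering of this variety, which is algebraic by the Riemann
existence theorem. Hence, for generic $u$, the Riemann--Roch spaces
$O_u\cap K_{\le A}$ and $P_u\cap K_{\le A}$ have bases consisting of algebraic
functions of $(\la,u)$.

\begin{Def}
Let $\La\subset K$ be given by conditions $f_s\in\La_s$, where the subspaces
$\La_s\subset M_s$ vanish for large $s$. We call $\La$ admissible if
$$
\La_0=M_0,\qquad \La_{-s}=\La_s^\perp\ \text{ and }\
\La_s\subset\La_{s-1}\ \text{ for }s\ne0.
$$
\end{Def}

These conditions say that $\La$ equals its $\Omega$-orthogonal complement and
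that $\pa\La\subset\La$. The simplest example is $K_{\le0}$. The form
$\langle\ ,\ \rangle$ descends to the graded space $H=\La/\pa\La$, whose pieces
are
\begin{equation}
H_s=\La_s/\La_{s+1}\quad(s\ne-1),\qquad H_{-1}=\La_{-1}. \label{H}
\end{equation}
The noninteger $s$ contribute $m-k$ to $\dim H$. The integers $s\ge0$
contribute $k$, and so do the integers $s<0$. Thus $\dim H=m+k=N$.

\begin{lem} \label{trans}
If $\La$ is admissible, then $K=O_u\oplus\La$ for generic $u$.
\end{lem}

\pf Choose $A>0$ with $K_{<-A}\subset\La\subset K_{\le A}$. By Lemma \ref{rr}
we have a linear map
\begin{equation}
\La/K_{<-A}\longrightarrow K/(O_u+K_{<-A})\cong K_{\le0}/K_{<-A}. \label{ind}
\end{equation}
Its kernel is $Z_u=O_u\cap\La$, and its matrix is algebraic in $u$. The two
sides have equal dimensions, so it suffices to show that $Z_u=0$ generically.

On a dense open set the $Z_u$ form a holomorphic bundle. For a local section
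$f$ we have $\pa_if\in\La$, and (\ref{var}), (\ref{res}) give
$$
0=\Omega(\pa_if,f)=\langle\pa_if,\pa f\rangle=-b_i(\pa f)^2.
$$
Thus $\pa f\in Z_u$. The operator $\pa$ lowers the leading exponent, so it is
nilpotent on the finite-dimensional space $Z_u$. It is also injective, since a
constant in $O_u$ is $W$-invariant. Hence $Z_u=0$. \epf

For generic $u$ there are therefore unique functions $\vp^j\in P_u\cap\La$ with
$b_i(\vp^j)=\delta_{ij}$, and
\begin{equation}
f=\sum_jb_j(f)\,\vp^j\qquad\text{for all }f\in P_u\cap\La. \label{exp}
\end{equation}
They are found from a finite linear system with algebraic coefficients, so they
are algebraic in $(\la,u)$. Let $\vp$ be the column with entries $\vp^j$. For
$f\in K$ put $\xi(f)=\langle\vp,f\rangle\in\C^N$.

\begin{teo} \label{con}
For any minimal sequence $\al$ and any admissible $\La$, the matrix
$V=V(\al,\La)$ with entries
$$
V_{ji}=-\langle\la\pa\vp^j,\vp^i\rangle-\tfrac12\delta_{ij}
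$$
is an algebraic solution of (\ref{iso}), and $\vp$ satisfies (\ref{L2}). The
map $\xi$ is an isometry of $H$ onto the space of solutions of (\ref{L0}), and
\begin{equation}
V\xi(v)=(s+\tfrac12)\,\xi(v),\qquad v\in H_s. \label{spec}
\end{equation}
The matrix $G$ of this solution is the Gram matrix of $\al$.
\end{teo}

\pf By (\ref{res}), $\langle\vp^i,\vp^j\rangle=\delta_{ij}$, so $V$ is
skew-symmetric by (\ref{parts}). The function $(u_j-\la)\pa\vp^j$ lies in
$P_u\cap\La$. Expand it in the orthonormal basis $\vp^i$ and use
$\langle\pa\vp^j,\vp^i\rangle=0$. This gives the first equation of (\ref{L2}).

For $i\ne j$ that equation shows that the coefficient (\ref{bi}) of $\pa\vp^j$
at $u_i$ is $V_{ji}/(u_j-u_i)=-\gamma_{ji}$. The function $\pa_i\vp^j$ lies in
$P_u\cap\La$. As in (\ref{var}), its only possibly nonzero coefficient is
$b_i=\gamma_{ji}$. By (\ref{exp}), $\pa_i\vp^j=\gamma_{ji}\vp^i$. Moreover,
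$(\pa+\sum_i\pa_i)\vp^j\in O_u\cap\La=0$. These are the remaining equations of
(\ref{L2}).

The classes of the $\vp^j$ are $N$ orthonormal vectors of $H$. So they form a
basis, and $\xi:H\to\C^N$ is an isometry. Pair (\ref{L2}) with a monomial
$v\in\La$ of exponent $s$. Since $\langle\pa\vp,v\rangle=0$, we obtain
(\ref{L0}) for $\xi(v)$ and, by (\ref{parts}), the relation (\ref{spec}). Thus
$V=\Psi\mu\Psi^{-1}$, where $\mu$ is a constant diagonal matrix and
$\pa_i\Psi=V_i\Psi$. This implies (\ref{iso}).

The map $x\mapsto(\vp,x)$ from $M$ to the solutions of (\ref{L2}) intertwines
$r_i$ with the monodromy around $u_i$. It takes the root $\al_i$ to the
solution (\ref{root}). Comparing the formulas for $r_i\al_j$ on the two sides,
we see that the Gram matrices agree. \epf

\section{Description of all algebraic solutions}

\begin{teo} \label{main}
Every algebraic solution of (\ref{iso}) is a direct sum of constant $2\times2$
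blocks and an algebraic solution with rational eigenvalues. The germs in $D$ of
algebraic solutions with rational eigenvalues are exactly the germs of the
solutions $V(\al,\La)$, where $\al$ is a minimal sequence of roots of a finite
Coxeter group and $\La$ is an admissible subspace. The pair $(\al,\La)$ is
determined by the germ up to an isometry of $M$.
\end{teo}

\pf In view of Lemma \ref{split} and Theorem \ref{con}, it remains to recover
$(\al,\La)$ from an algebraic solution $V$ with rational eigenvalues. By
Proposition \ref{nec}, the solutions (\ref{root}) form a minimal sequence in
their span $M$. Define $M$-valued functions $\vp^j$ by requiring that
$(\vp^j,x)$ be the $j$th component of the solution $x$, for every $x\in M$.
Then $\vp^j\in P_u$, $b_i(\vp^j)=\delta_{ij}$, and the column $\vp$ satisfies
(\ref{L2}). We shall show that exactly one admissible $\La$ contains the
$\vp^j$ for all $u$ near $u^0$. By (\ref{exp}) and (\ref{L2}), this will prove
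the theorem.

Let $\La^\circ\subset K$ be the linear span of all $\pa^l\vp^j(\la,u^0)$,
$l\ge0$. Let $\La$ be its $\Omega$-orthogonal complement.

1) {\it $\La^\circ\subset\La$.} Differentiation of (\ref{L2}) gives
\begin{equation}
\la\pa^{l+1}\vp=U\pa^{l+1}\vp-(V+\tfrac12+l)\,\pa^l\vp. \label{dl}
\end{equation}
Let $I_l$ be the matrix with entries $\langle\pa^l\vp^i,\vp^j\rangle$. Then
$I_0=1$ by (\ref{res}), while (\ref{parts}) and (\ref{dl}) give
$$
[U,I_{l+1}]=[V,I_l]+lI_l.
$$
If the right side vanishes, as it does for $l=0$, then $I_{l+1}$ is diagonal.
The diagonal part of the next equation then gives $I_{l+1}=0$. So $I_l=0$ for
all $l\ge1$. By (\ref{parts}), $\Omega$ vanishes on $\La^\circ$.

2) {\it $\vp^j(\la,u)\in\La$ for all $u$ near $u^0$.} By (\ref{L2}), all
$u$-derivatives of $\vp^j$ at $u^0$ lie in $\La^\circ$. So for $f\in\La^\circ$
the holomorphic function $\Omega(\vp^j(\la,u),f)$ has zero Taylor series.

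3) {\it $\La$ is graded and $\pa\La\subset\La$.} The operators $\pa$ and
$\la\pa$ preserve $\La^\circ$ by (\ref{dl}). They are skew with respect to
$\Omega$, so they preserve $\La$. Choose $A>0$ with
$\La^\circ\subset K_{\le A}$. Then $\La$ contains $K_{<-A}$ and $M_0$. The
operator $\la\pa$ is diagonalizable on $K/K_{<-A}$, so $\La$ is given by
subspaces $\La_s\subset M_s$.

4) {\it $\La\cap O_{u^0}=0$.} Let $0\ne f\in O_{u^0}$. The roots span $M$, so
some $(f,\al_i)$ is a nonzero series in half-odd powers of $\la-u_i^0$. Hence
there is a least $l\ge1$ with $\pa^lf\notin O_{u^0}$. Then $\pa^lf\in P_{u^0}$,
and for some $j$
$$
\Omega(\pa^{l-1}\vp^j,f)=\pm\langle\vp^j,\pa^lf\rangle=\pm b_j(\pa^lf)\ne0.
$$

By 1), the $\Omega$-orthogonal complement of $\La$ lies in $\La$. So
$\La_s^\perp\subset\La_{-s}$, and $\dim\La_s+\dim\La_{-s}\ge\dim M_{-s}$ for
$s>0$. By 4), the map (\ref{ind}) at $u^0$ is injective, so
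$$
\sum_{s\ge-A}\dim\La_s\le\sum_{-A\le s\le0}\dim M_s.
$$
Together these inequalities force $\La_s=0$ for $s>A$ and
$\La_{-s}=\La_s^\perp$ for $s\ne0$. Thus $\La$ is admissible.

Any admissible subspace containing the $\vp^j(\la,u^0)$ contains $\La^\circ$.
Taking orthogonal complements, we see that it lies in $\La$. Taking them again,
we see that it contains $\La$. \epf

In particular, algebraic solutions are always diagonalizable. The answer to
Dubrovin's question can be read from the Stokes matrix alone.

\begin{cor}
Let $N\ge3$, and let $S$ be an upper unitriangular matrix with connected graph.
Then $S$ is the Stokes matrix of an algebraic solution of (\ref{iso}) if and
only if its braid orbit is finite and every Jordan block of $S^{-1}S^T$ with
eigenvalue $-1$ has size two.
\end{cor}

\pf By Lemma \ref{mon} we may assume that the orbit is finite. By Lemma
\ref{fin}, $G$ is then the Gram matrix of roots generating a finite Coxeter
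group, and any solution with this Stokes matrix has rational eigenvalues. For
the eigenvalue $1$, the operator $c$ has $k$ Jordan blocks of size two and
$N-m-k$ of size one. Now apply Theorems \ref{con} and \ref{main}. \epf

\section{Algebraic potentials and nonlocal Hamiltonian operators}

For a solution $V(\al,\La)$, choose monomials $v_1,\ldots,v_N\in\La$ that give
a basis of $H$, and put $\psi_a=\xi(v_a)$. By (\ref{spec}), the exponent of
$v_a$ is $\mu_a-\frac12$. If no component of $\psi_1$ vanishes identically,
Lemma \ref{dub} gives a Frobenius manifold $\mathcal F(\al,\La,v_1)$. For
irreducible $V$ this condition is automatic, because
$\pa_i\psi_{j1}=\gamma_{ji}\psi_{i1}$ for $i\ne j$. Note that $V$ is
irreducible if $W$ is, since a splitting of $V$ splits $G$.

Let $\pi_u:K\to O_u$ be the projection along $\La$. For $f,g\in K$ such that
$f$ has no term with $\la^{-1}$, put
$$
Q(f,g)=-\langle\pi_u\pa^{-1}f,\,g\rangle,
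$$
where $\pa^{-1}$ is termwise integration. This is an algebraic function of $u$.

\begin{teo} \label{pot}
1) The semisimple algebraic Frobenius manifolds are, locally, exactly the
manifolds $\mathcal F(\al,\La,v_1)$. For each of them all coefficients of the
operator (\ref{op}) are algebraic in the canonical coordinates.

2) The operator (\ref{op}) of a semisimple Frobenius manifold has algebraic
coefficients in the flat coordinates if and only if the manifold is in this
list and $d\ne1$.

3) The potential of a semisimple Frobenius manifold is algebraic if and only if
the manifold is in this list, $d\ne3$, and no $\mu_a$ equals $\pm\frac12$. In
this case, with $\hat v=\pa^{-1}v_1$, one can take
\begin{equation}
t_a=\psi_a^T\xi(\hat v),\qquad
\Phi=\tfrac12Q(\hat v,\hat v)-t^aQ(v_a,\hat v)+\tfrac12t^at^bQ(v_a,v_b).
\label{Phi}
\end{equation}
\end{teo}

The proof needs one lemma that produces algebraic primitives and one that
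excludes them.

\begin{lem} \label{prim}
If $f$ has no term with $\la^{-1}$, then $dQ(f,g)=\sum_i\xi_i(f)\xi_i(g)\,du_i$.
\end{lem}

\pf Put $h=\pi_u\pa^{-1}f$. Since $h-\pa^{-1}f\in\La$, we have $\pa_ih\in\La$
and $b_i(\pa h)=\langle\vp^i,\pa h\rangle=\langle\vp^i,f\rangle$. By
(\ref{var}) and (\ref{exp}), $\pa_ih=-\xi_i(f)\vp^i$. It remains to pair this
with $g$. \epf

Let $Y\in\cY_1$. By Proposition \ref{nec}, $(c-1)Y\in\cR$, and (\ref{cox})
gives
\begin{equation}
z^{-1/2}Y=\sum_{n\ge-n_0}y_n(u)z^n+\frac{\log z}{2\pi\ii}\,z^{-1/2}(c-1)Y.
\label{yn}
\end{equation}
The factor multiplying the logarithm is entire. The coefficients satisfy
$\pa_iy_n=V_iy_n+E_iy_{n-1}$.

\begin{lem} \label{log}
If $y_n\ne0$ for some $n<0$, then the form $\sum_i(y_{-1})_i^2\,du_i$ has no
algebraic primitive.
\end{lem}

\pf One primitive is the finite sum $h=\sum_{n\ge0}(-1)^ny_n^Ty_{-1-n}$, since
the sum for $\pa_ih$ telescopes. By assumption $Y\notin\cR$. By Proposition
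\ref{nec} and Lemma \ref{col}, there is a collision vector
$\delta=z^{1/2}\sum_{n\ge0}\delta_nz^n$ with $[\delta,Y]\ne0$. The constant
term in the definition of the pairing is
$$
[\delta,Y]=\ii\sum_{n\ge0}(-1)^n\delta_n^Ty_{-1-n}.
$$
The continuation (\ref{tv}) leaves $y_n$ unchanged for $n<0$ and adds
$2l[\delta,Y]\delta_n$ to it for $n\ge0$. So it adds the nonzero constant
$-2\ii l[\delta,Y]^2$ to $h$. Hence $h$ has infinitely many branches. \epf

{\it Proof of Theorem \ref{pot}.} 1) If the metric is algebraic, so are
$\psi_1$, $\gamma_{ji}=\pa_i\psi_{j1}/\psi_{i1}$ and $V$. The vector $\psi_1$
is homogeneous of degree $\mu_1$, so $\mu_1\in\Q$. Since $\psi_1$ has no zero
components, every $2\times2$ summand of $V$ has the eigenvalues $\pm\mu_1$. By
Theorem \ref{main}, all eigenvalues of $V$ are rational and $V=V(\al,\La)$.
Conversely, for this solution all $\psi_{ia}$ are algebraic. Hence so are the
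metric, its connection and the affinors $C_a$.

2) If the $\Phi_{abc}$ are algebraic in $t$, so are the eigenvalues $u_i$ of
$\cU$. Then the $t^a$ are algebraic in $u$, and the manifold is in the list.
Conversely, if it is in the list and the $t^a$ are algebraic in $u$, then the
$\Phi_{abc}$ are algebraic in $t$ by 1). So we must decide when the $t^a$ are
algebraic in $u$.

If $d\ne1$, the exponent of $v_1$ is not $-1$, and $\hat v$ is defined. By
(\ref{L2}), the vector $y=\xi(\hat v)$ satisfies
\begin{equation}
\pa_iy=V_iy+E_i\psi_1. \label{y}
\end{equation}
For any solution of (\ref{y}) we have $\pa_i(\psi_a^Ty)=\psi_{ia}\psi_{i1}$. So
$t_a=\psi_a^Ty$ and $y=t^a\psi_a$ for a suitable origin of the flat
coordinates. Thus the $t^a$ are algebraic.

For the case $d=1$, recall \cite[Lecture 2]{D2} that (\ref{L1}) has a
fundamental matrix
\begin{equation}
\Psi\,(1+O(z))\,z^\mu z^R, \label{lev}
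\end{equation}
where $\mu=\operatorname{diag}(\mu_a)$ and the constant matrix $R$ raises the
eigenvalues of $\mu$ by positive integers. If $\mu_a=-\frac12$, the $a$th
column lies in $\cY_1$ and has $y_{-1}=\psi_a$. By Lemma \ref{log} and
(\ref{rec}), $\Phi_{aa}$ is then not algebraic in $u$. For $d=1$ this applies
to $\Phi_{11}=t_1$.

3) For a solution $y=t^a\psi_a$ of (\ref{y}), the formula (\ref{rec}) gives
\begin{equation}
\begin{split}
\sum_i\psi_{ia}y_i\,du_i&=d\,(t^b\Phi_{ab}-\Phi_a),\\
\sum_iy_i^2\,du_i&=d\,(2\Phi-2t^a\Phi_a+t^at^b\Phi_{ab}).
\end{split} \label{two}
\end{equation}
Under the stated conditions none of $v_a,\hat v$ has exponent $-1$. Take
$y=\xi(\hat v)$. By Lemma \ref{prim}, the functions $Q(v_a,v_b)$,
$Q(v_a,\hat v)$ and $Q(\hat v,\hat v)$ differ by constants from $\Phi_{ab}$ and
the two functions in (\ref{two}). This proves (\ref{Phi}), up to an inessential
quadratic polynomial.

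Conversely, let $\Phi$ be algebraic in $t$. By the proof of 2), the manifold is
in the list, and $t^a$, $\Phi$ and the derivatives of $\Phi$ are algebraic in
$u$. We have seen that this excludes $\mu_a=-\frac12$. Since $V$ is
skew-symmetric, it also excludes $\mu_a=\frac12$. If $d=3$, the first column of
(\ref{lev}) lies in $\cY_1$ and has $y_{-2}=\psi_1$. Then $y_{-1}$ solves
(\ref{y}), and (\ref{two}) contradicts Lemma \ref{log}. \epf

\section{Polynomial solutions, quantum cohomology and examples}

Dubrovin conjectured \cite[Lecture 5]{D2} that irreducible semisimple
polynomial Frobenius manifolds are orbit spaces of finite Coxeter groups.
Hertling \cite[Theorem 5.25]{He} proved that a generically semisimple germ at a
zero of $E$, with all degrees positive, is a product of such orbit spaces. We
can now remove the assumption on the degrees.

\begin{teo}
If the potential of a semisimple Frobenius manifold is a polynomial, then all
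its degrees are positive. Consequently, the manifold is a product of orbit
spaces of finite Coxeter groups.
\end{teo}

\pf The manifold is in the list of Theorem \ref{pot}, and the $t^a$ are
algebraic in $u$. If $d_a=0$, then
$t^a(\epsilon u)=t^a(u)+\nu^a\log\epsilon$, so $\nu^a=0$. Hence $\cU=0$ at
$t=0$. In the frame $\Psi$ the systems (\ref{L1}), (\ref{L2}) read
\begin{align*}
\pa_zY&=(\cU+\mu/z)Y, & \pa Y/\pa t^a&=zC_aY,\\
(\cU-\la)\pa\vp&=(\mu+\tfrac12)\vp, & \pa\vp/\pa t^a&=-C_a\pa\vp.
\end{align*}
They are defined and compatible for all $t\in\C^N$. The monodromy of the first
system around $z=0$ can be computed at $t=0$, so $c$ is diagonalizable. By
Proposition \ref{nec}, $k=0$ and $m=N$. Thus no $\mu_a$ equals $\pm\frac12$,
and the whole monodromy group of the second system in the $\la$-plane is
finite.

Take a ball $B$ about $t=0$ on which the eigenvalues of $\cU$ have modulus less
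than $1$. Consider the solutions of the second system near $B\times\{\la=1\}$.
Let $B^\circ\subset B$ be the connected dense open set where the eigenvalues
are distinct. The monodromy group acting on these solutions is the same for all
$t\in B^\circ$. Choose a basis $\vp_{(1)},\ldots,\vp_{(N)}$ orthonormal for an
invariant Hermitian form, and put
$$
h_a(\la,t)=\sum_{j=1}^N\big|\big((\cU-\la)\vp_{(j)}\big)^a\big|^2.
$$
For $t\in B^\circ$ this function of $\la$ is single-valued, and it is bounded
near each $u_i$ by (\ref{root}). So it is subharmonic, and
$h_a(\epsilon,t)\le\max_{|\la|=1}h_a(\la,t)$ for $0<\epsilon<1$. Fix $\epsilon$
and let $t\to0$. The function $h_a(\la,0)$ is a positive multiple of
$|\la|^{1-2\mu_a}$, so $\mu_a\le\frac12$. The spectrum is symmetric and omits
$\pm\frac12$. Hence $|\mu_a|<\frac12$ for all $a$, and $d_a=1+\mu_1-\mu_a>0$.
Hertling's theorem completes the proof. \epf

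The list of Theorem \ref{pot} also contains manifolds whose potentials involve
exponentials, such as the orbit spaces of extended affine Weyl groups
\cite{DZ}. Among Gromov--Witten potentials of projective manifolds it contains
only two.

\begin{cor}
Let $X$ be a connected projective manifold whose even big quantum cohomology
converges and is generically semisimple. Suppose that its structure constants
are algebraic functions of the exponentials of the coordinates on $H^2(X)$ and
of the remaining flat coordinates. Then $X$ is a point or the projective line.
\end{cor}

\pf The Frobenius manifold is algebraic, with $d=\dim X$. In (\ref{lev}), $\mu$
equals $j-d/2$ on $H^{2j}(X)$, and $R$ is multiplication by $c_1(X)$
\cite[Lecture 2]{D2}. Use (\ref{lev}) to identify $\cY$ with the cohomology.
The operator $c=\pm e^{2\pi\ii R}$ has finite order on $\cY/\cR$ and is trivial
on $\cR$. So $\operatorname{im}R\subset\cR\subset\ker R$. In particular the
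solution $\Psi(1+O(z))z^{1-d/2}c_1(X)$ lies in $\cR$, and it is therefore
$O(z^{1/2})$. Hence $d\le1$ or $c_1(X)=0$.

If $c_1(X)=0$, the dimension axiom shows that quantum multiplication by a class
of positive degree raises degrees. It is then nilpotent, so $X$ is a point. A
curve of positive genus contains no rational curves, and its quantum cohomology
is not semisimple. \epf

We finish by comparing the list with the conjecture on quasi-Coxeter classes.
By (\ref{H}) and (\ref{spec}), exactly $2k$ of the $\mu_a$ lie in
$\frac12+\mathbb Z$. If there are none, then $N=m$ and $w$ is a quasi-Coxeter
element of $W$, as the conjecture predicts. If moreover all $|\mu_a|<\frac12$,
then $\La=K_{\le0}$. Positivity of the degrees alone implies neither condition.

Indeed, let $N\ge2$, and let $W$ be any irreducible finite Coxeter group of
rank $N-1$. Take its simple roots as $\al_2,\ldots,\al_N$ and put
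$\al_1=\al_2$. This sequence is minimal, with $k=1$. Modify $K_{\le0}$ in two
places, setting $\La_1=M_0$ and $\La_{-1}=0$. The result is admissible. The
eigenvalues of $V$ are $\pm\frac32$ and $N-2$ numbers in $(-\frac12,\frac12)$.
Choose $v_1$ of exponent $1$. We obtain an irreducible Frobenius manifold with
$d=-3$ and all degrees in $[1,4]$. Its potential is algebraic by Theorem
\ref{pot}. However, $S+S^T$ is degenerate and $S^{-1}S^T$ has infinite order,
so $S$ is not the Stokes matrix of a quasi-Coxeter class.

Here is an explicit example of this kind for $N=3$. As in \cite{Mo}, put
$$
\Phi=\tfrac12(t^1)^2t^3+\tfrac12t^1(t^2)^2+f(t^2,t^3).
$$
Then (\ref{wdvv}) becomes $f_{333}=f_{223}^2-f_{222}f_{233}$, or equivalently
\begin{equation}
df_{22}\wedge df_{23}+dt^2\wedge df_{33}=0. \label{f}
\end{equation}
Define $f$ in terms of two parameters $x,y$ by
$$
t^2=-\frac{x^3y^2}{2},\qquad t^3=\frac{x^4y^3}{4}+\frac{y^2}{2},\qquad
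f=\frac{x^8y^5}{32}-\frac{x^4y^4}{32}+\frac{y^3}{3}.
$$
Differentiation gives
$$
f_{22}=\frac{3x^2y}{2}-\frac1{2x^2},\qquad f_{23}=x,\qquad f_{33}=\frac1y,
$$
and (\ref{f}) follows at once. At $x=y=1$ the eigenvalues of $C_2$ are the
three distinct roots of $13\tau^3+44\tau^2+28\tau+8$, so the solution is
semisimple. Its degrees are $1,\frac52,4$, its charge is $-3$, and
$\mu=\operatorname{diag}(\frac32,0,-\frac32)$. Thus $k=1$, and this
three-dimensional algebraic potential belongs to a Coxeter group of rank two.

\end{document}
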